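\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbf E}\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\vf}{\varphi}\newcommand{\ve}{\varepsilon}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Inv}{\operatorname{Inv}}

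\begin{document}

\title[Global fluctuation theorem for the Lorentz gas]
{Global large deviations and the fluctuation theorem for the Lorentz gas
under small external forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a finite horizon periodic Lorentz gas kept out of equilibrium by
small time-reversible forces. Demers, Rey-Bellet and Zhang proved the
Gallavotti--Cohen symmetry $e(a)=e(1-a)$ for this model on a bounded interval
of parameters, under a smallness condition on the forces that depends on the
interval. We prove it for all real $a$ under a single smallness condition, and
obtain the fluctuation relation throughout the interior of the domain of the
rate function, in both discrete and continuous time. These results follow from
a full large deviation principle for empirical measures, whose rate function is
the Lyapunov exponent minus the entropy. This principle appears to be new even
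in the absence of forces. The main tool is a construction of open sets of
trajectories between two orbits that approach one another and then separate.
\end{abstract}

\maketitle

\section{Introduction}

In the periodic Lorentz gas, a point particle moves on the two-torus and is
reflected by finitely many disjoint convex scatterers. The collision map
preserves a smooth measure $\mu_0$, which is ergodic by the work of Sinai
\cite{Si} and exponentially mixing by that of Young \cite{Y98}; a general
reference is \cite{CM}. A weak electric field together with a thermostat turns
the gas into a model of electrical conduction. Its steady state, an SRB measure
$\mu_\bE$, was constructed by Chernov, Eyink, Lebowitz and Sinai \cite{CELS}.
More general forces, acting during flights or at collisions, were treated in
\cite{Ch01,Ch08,CZZ,DZ}.

For such systems the entropy production $s$ is the rate of phase space
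contraction. The fluctuation relation predicts that a time average of $s$ over
$n$ steps is about $e^{nz}$ times more likely to equal $z$ than $-z$. It was
found numerically by Evans, Cohen and Morriss \cite{ECM}. Evans and Searles
\cite{ES} derived it for systems started in equilibrium, and Gallavotti and
Cohen \cite{GC} for steady states of reversible Anosov systems. See \cite{CJPS}
for a recent account.

For the forced Lorentz gas, the steady state relation is due to Demers,
Rey-Bellet and Zhang \cite{DRZ}. Their theorem is local: it covers a window of
values of $z$ on which a weighted transfer operator can be shown to have a
spectral gap. To our knowledge, the other large deviation results for the
Lorentz gas are also either local \cite{RY,DZ,CWZ} or upper bounds \cite{MN}.
The thermodynamic formalism of the unforced map has since been extended to
geometric potentials by Baladi and Demers \cite{BD} and to piecewise H\"older
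potentials by Carrand \cite{Ca1}; see the survey \cite{DL}. These works require
a gap between the pressure and the contribution of the singularities, which is
not known for arbitrary multiples of a given observable. Climenhaga and Day
\cite{CD} recently obtained an unconditional result for the measure of maximal
entropy.

Here we prove a full large deviation principle for the empirical measures of
the Lorentz gas, with or without small forces, and with no gap condition. From
it we deduce the fluctuation relation with no restriction on the size of the
deviation, for the map and for the flow. For a constant field we obtain the
vector form of the relation for the electric current.

The rate function has the form familiar from uniformly hyperbolic dynamics
\cite{OP,Y90,Ki}, and our upper bound follows the classical pressure argument.
We run it on a compact space of orbits, a variant of the coding space of
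\cite{CD}, where entropy is upper semicontinuous (compare \cite{Ca2}). The
difficulty is the lower bound. An invariant measure can approach the
singularities too quickly for Pesin theory to apply \cite{CDLZ}. A finite
Lyapunov exponent controls nearly tangential collisions, but says nothing
directly about flights that narrowly miss a scatterer. Near misses on both
sides of an orbit could leave very little room for other orbits to follow it.

We therefore follow two typical orbits, which come close to one another and
separate in both the past and the future. They play the role of the bispecial
words of symbolic dynamics. No scatterer fits between two nearby trajectories,
and we show that the room between them is what the Lyapunov exponent predicts,
up to an arbitrarily small exponential factor. Chernov's growth lemma then lets
us join such orbit segments at a comparable cost. A similar tolerance for small
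exponential losses of scale is used by Chung, Rivera-Letelier and Takahasi
\cite{CRT} for interval maps.

Section~\ref{sec:results} describes the model and states the results.
Section~\ref{sec:frame} collects the properties of the collision map that we
need, and Section~\ref{sec:connect} shows how to connect short curves. The large
deviation principle is proved in Section~\ref{sec:ldp}, and the fluctuation
theorems in Section~\ref{sec:ft}. Estimates concerning a single flight are
deferred to Appendix~\ref{app}.

\subsection{Local and global fluctuation relations}

Let $T$ be the forced collision map, write $S_ng=\sum_{k=0}^{n-1}g\circ T^k$,
and set
\[
e_\mu(a)=\lim_{n\to\infty}\frac1n\log\mu\big(e^{-aS_ns}\big)
\]
when the limit exists. The main theorem of \cite{DRZ} says that for each
$a_0>0$ there is $\ve_1(a_0)>0$ with the following property. For forces smaller
than $\ve_1(a_0)$, the functions $e_{\mu_0}$ and $e_{\mu_\bE}$ exist and agree
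on $[-a_0,1+a_0]$, where they are analytic and symmetric about $1/2$. The
fluctuation relation follows for those $z$ which occur as slopes on this
interval. Enlarging $a_0$ requires weakening the force, so for a given system
this leaves the larger fluctuations untreated.

The restriction cannot be removed by a formal argument. The measure $\mu_\bE$
is in general singular with respect to $\mu_0$, so the two could weigh rare
events differently, and in other singular models the relation does have to be
modified for large $z$ \cite{BGGZ}. We show that this does not happen for the
Lorentz gas.

\section{The Model and the Main Results}\label{sec:results}

Place finitely many disjoint closed convex scatterers on $\mathbb T^2$, with
$C^3$ boundaries of curvature $\cK>0$, so that the horizon is finite. The
collision space $M$ is a finite union of cylinders with the usual coordinates
$(r,\vf)$, where $r$ is arclength and $\vf\in[-\pi/2,\pi/2]$ is the angle of
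the outgoing velocity with the normal. Put $\cS_0=\{\cos\vf=0\}$. The unforced
map $T_0$ preserves the probability measure
$d\mu_0=\mathrm{const}\cdot\cos\vf\,dr\,d\vf$.

\subsection{Assumptions}

We use the setting of \cite{CZZ,DRZ}. Between collisions $\dot q=p$ and
$\dot p=\bF(q,p)$. Each elastic reflection is followed by a twist
$\bG:M\to M$. We write $\bE=(\bF,\bG)$.

\smallskip\noindent{\bf (A1)} The motion is restricted to a compact level
surface $\Omega$ of a smooth integral, on which the speed is a smooth positive
function of the position $q$ and the direction $\theta$.

\smallskip\noindent{\bf (A2)} The time between successive non-tangential
collisions lies in $[\tau_*,\tau_*^{-1}]$.

\smallskip\noindent{\bf (A3)} We have $\|\bF\|_{C^1}<\ve$ and
$\|\bG-\mathrm{Id}\|_{C^1}<\ve$, and the $C^2$ norms of $\bF$ and $\bG$ are at
most $C_0$.\footnote{In \cite{DRZ} the uniform bound is stated in a norm
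$C^{1+\alpha_0}$. We use the uniformity of $C_0$ only to obtain uniform
constants in the known estimates of Section~\ref{sec:known}.}

\smallskip\noindent{\bf (A4)} The flow $\Phi^t$ on $\Omega$ is
time-reversible, and $\bG$ fixes every point of $\cS_0$.

\smallskip
We fix the table, $\tau_*$, $C_0$, and bounds for the speed function, its
reciprocal and its derivatives. Let $\cF(\ve)$ be the resulting family of
collision maps $T=\bG\circ T_\bF$, where $T_\bF$ is the map without twist. In
terms of arclength $u$, a free trajectory solves
\begin{equation}\label{eq:ode}
q'=\bv:=(\cos\theta,\sin\theta),\qquad
\theta'=\kappa(q,\theta):=\bF\cdot\bv^\perp/|p|^2,
\end{equation}
and $\|\kappa\|_{C^1}=O(\ve)$. With $\iota(r,\vf)=(r,-\vf)$, reversibility gives
$\iota T_\bF\iota=T_\bF^{-1}$ and $\iota\bG\iota=\bG^{-1}$. Thus
\[
i:=\bG\circ\iota\quad\text{satisfies}\quad
i\circ i=\mathrm{Id},\qquad i\circ T\circ i=T^{-1}.
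\]
The flight starting at $iTx$ retraces the flight starting at $x$. The entropy
production is $s=-\log J_{\mu_0}T$, where $J_{\mu_0}$ denotes the Jacobian with
respect to $\mu_0$. We write $\tau$ for the duration of a flight and
$\Delta\in\R^2$ for its displacement.

\subsection{The space of orbits}

Lift the table to the plane and choose one lift of each scatterer as a starting
place. A \emph{cell} is the set of $x\in M\setminus\cS_0$ on a given scatterer
whose trajectory first meets a given lifted scatterer, the \emph{target}, and
does so transversally. There are finitely many cells, and they are open and
disjoint. Let $M\setminus\cS_n$ be the set of $x$ for which $x,\dots,T^{n-1}x$
all lie in cells. We say that $T^n$ is \emph{smooth} on a set if the set avoids
$\cS_n$, and similarly for $T^{-n}$. The set $M'$ where all iterates are smooth
has full Lebesgue measure.

Let $\widehat M$ be the disjoint union of the closures of the cells. Its
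elements are pairs $(x,P)$ with $x\in\overline P$. We give it the distance
$\min\{|x-y|,1\}$ within a cell and the distance $1$ between different cells.
Identify each $x\in M'$ with its orbit in $\widehat M^{\Z}$, and let $X$ be the
closure of $M'$ in the product topology. Then $X$ is compact and metrizable,
and the shift $\sigma$ is a homeomorphism of $X$ extending $T$.

We write $\bx=(x_k,P_k)_{k\in\Z}$ for points of $X$, and $D_k(\bx,\by)$ for the
distance in $\widehat M$ between the $k$th coordinates. An \emph{$n$-lift} of
$z\in M\setminus\cS_n$ is a point $\bz\in X$ with $z_k=T^kz$ for $0\le k\le n$.
Lifts exist because $M'$ is dense and $X$ is compact.

Every function that is uniformly continuous on each cell extends continuously
to $X$. By Lemma~\ref{lem:flight} this includes $s$, $\tau$ and $\Delta$. The
map $i$ reverses orbits flight by flight, so it extends to a continuous
involution of $X$ with $i\sigma i=\sigma^{-1}$.

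Let $\Prob(X)$ be the space of probability measures on $X$ with the weak
topology, and $\Inv(X)$ the subset of invariant ones. In Lemma~\ref{lem:psi} we
construct a continuous function $\psi:X\to(-\infty,\infty]$ with
$\log\|DT^n\|=S_n\psi+O(1)$ on $M'$. For $\nu\in\Inv(X)$ we call
$\chi(\nu)=\nu(\psi)$ the Lyapunov exponent, and we write $h(\nu)$ for the
entropy, which is finite. Define
\[
I(\nu)=\begin{cases}\chi(\nu)-h(\nu),&\nu\in\Inv(X),\\
+\infty,&\text{otherwise,}\end{cases}
\qquad
\cE_n(x)=\frac1n\sum_{k=0}^{n-1}\delta_{T^kx}\in\Prob(X).
\]

\subsection{Statement of results}

The initial distribution may be any measure that is admissible in the sense of
Definition~\ref{def:adm}. Both $\mu_0$ and the SRB measure $\mu_\bE$ are
admissible.

\begin{theorem}[Full large deviation principle]\label{thm:ldp}
There is $\ve_0>0$ such that the following holds for every $T\in\cF(\ve_0)$.
The function $I$ is nonnegative, convex and lower semicontinuous. For every
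admissible $\mu$, every open $O\subset\Prob(X)$ and every closed
$F\subset\Prob(X)$,
\[
\liminf_{n\to\infty}\frac1n\log\mu(\cE_n\in O)\ge-\inf_OI,\qquad
\limsup_{n\to\infty}\frac1n\log\mu(\cE_n\in F)\le-\inf_FI .
\]
\end{theorem}

By the contraction principle, $S_ng/n$ satisfies the large deviation principle
for every continuous $g:X\to\R^l$, with the convex rate function
$I_g(z)=\inf\{I(\nu):\nu(g)=z\}$.

\begin{theorem}[Global fluctuation theorem]\label{thm:ft}
Let $T\in\cF(\ve_0)$ and let $\mu$ be admissible.
\begin{enumerate}
\item For every $\nu\in\Inv(X)$ we have $I(i_*\nu)=I(\nu)+\nu(s)$.
\item For every $a\in\R$ the limit $e_\mu(a)$ exists and equals
\[
e(a):=\max_{\nu\in\Inv(X)}\{h(\nu)-\chi(\nu)-a\nu(s)\}.
\]
In particular it does not depend on $\mu$. Moreover $e(a)=e(1-a)$ for all
$a\in\R$.
\item For all $z\in\R$ we have $I_s(-z)=I_s(z)+z$. Let
$z_*=\sup\{\nu(s):I(\nu)<\infty\}$. If $|z|<z_*$, then
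\begin{equation}\label{eq:ratio}
\lim_{\delta\to0}\lim_{n\to\infty}\frac1n\log
\frac{\mu(|\frac1nS_ns-z|\le\delta)}{\mu(|\frac1nS_ns+z|\le\delta)}=z .
\end{equation}
If $|z|>z_*$ and $\delta$ is small, both probabilities decay faster than any
exponential.
\end{enumerate}
\end{theorem}

For the flow, let $\Sigma_t$ be minus the logarithm of the Jacobian of $\Phi^t$
with respect to $dq\,d\theta$. For continuous $g:X\to\R^l$ put
\[
\tilde I_g(z)=\inf\{I(\nu)/\nu(\tau):\nu(g)=z\,\nu(\tau)\}.
\]

\begin{theorem}[Continuous time]\label{thm:flow}
Let $T\in\cF(\ve_0)$, and start the flow either from normalized volume on
$\Omega$ or from its steady state, the suspension of $\mu_\bE$.
\begin{enumerate}
\item $\Sigma_t/t$ satisfies the large deviation principle with speed $t$ and
convex rate function $\tilde I_s$, and $\tilde I_s(-z)=\tilde I_s(z)+z$ for all
$z\in\R$. The analogue of \eqref{eq:ratio} holds in the interior of
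$\{\tilde I_s<\infty\}$.
\item Consider a constant field $\mathbf e$ with a Gaussian thermostat, that
is, $|p|=1$, $\bF=\mathbf e-(\mathbf e\cdot p)p$ and $\bG=\mathrm{Id}$. The
current $\frac1t\int_0^tp(t')\,dt'$ satisfies the large deviation principle
with rate function $\tilde I_\Delta$, and
\[
\tilde I_\Delta(-j)=\tilde I_\Delta(j)+\mathbf e\cdot j
\qquad\text{for all }j\in\R^2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\mu_\bE$ is ergodic, the upper bound gives $I(\mu_\bE)=0$. Hence
$z_*\ge\mu_\bE(s)$, and the interval in \eqref{eq:ratio} is nonempty whenever
the mean entropy production is positive. We do not claim that $e$ is analytic
outside the interval treated in \cite{DRZ}. Our proof does not need
differentiability of $e$, and it leaves open whether phase transitions occur.
\end{remark}

\section{Dynamical Framework}\label{sec:frame}

Throughout, $\ve_0$ is small and $T\in\cF(\ve_0)$. A constant is \emph{uniform}
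if it does not depend on $T$. Terms $O(\ve)$ are uniform, whereas generic
positive constants $C$ and $c$ may depend on $T$. We write $B(x,t)$ for a
closed disc in $M$, and $|A\cap W|$ for the arclength measure of a set $A$ on a
curve $W$. The Jacobian of $T^n$ along $W$ is $J_WT^n$.

\subsection{Known properties}\label{sec:known}

We use the following facts.

\smallskip\noindent{\bf (H1) Hyperbolicity.} There is $\Lambda>1$ such that
$\|DT^{\pm n}\|\ge c\Lambda^n$ wherever these maps are smooth.

\smallskip\noindent{\bf (H2) Unstable curves.} There is a class $\cW$ of $C^2$
curves in $M\setminus\cS_0$, with uniformly bounded curvature and with slopes
in a uniform interval $[B_0^{-1},B_0]$. It is closed under taking subcurves and
contains all line segments of a certain fixed slope. If $W\in\cW$ lies in a
cell, then $TW\in\cW$.

\smallskip
These curves have uniformly bounded length. We call the curves $iW$, $W\in\cW$,
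\emph{stable}. A curve is \emph{homogeneous} if it crosses none of the lines
$|\vf|=\pi/2-k^{-2}$, $k\ge k_0$, where $k_0$ is a fixed large integer.

\smallskip\noindent{\bf (H3) Distortion and growth.} There are uniform
constants $C_1$ and $\vartheta<1$ with the following property. If $W\in\cW$ is
homogeneous, then $T^nW$ is, up to a countable set, the disjoint union of a
family $\cG_n(W)\subset\cW$ of homogeneous curves. On each $V\in\cG_n(W)$ the
map $T^{-n}$ is smooth, and its Jacobian varies by a factor of at most $C_1$.
Moreover,
\begin{equation}\label{eq:growth}
\sum_{V\in\cG_n(W)}\frac{|T^{-n}V|}{|V|}\le C_1(\vartheta^n+|W|).
\end{equation}

\smallskip\noindent{\bf (H4) Steady state.} The measures $T^n_*\mu_0$ converge
weakly to the ergodic SRB measure $\mu_\bE$, and $\mu_\bE(M')=1$.

\smallskip\noindent{\bf (H5) Equidistribution for the unforced map.} We have
$|W|^{-1}\int_Wg\circ T_0^n\to\mu_0(g)$. The convergence is uniform over curves
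as in (H2) with length bounded below, and over $g$ with bounded Lipschitz norm.

\smallskip
For $\bG=\mathrm{Id}$, properties (H1)--(H4) are due to Chernov
\cite{Ch01,Ch08}. With twists, the hyperbolicity, curvature, distortion and
one-step expansion estimates are \cite[Theorem~2.10]{DZ}.\footnote{There they
are written mainly for stable curves. Transporting them by $i$ replaces the
strips and line segments by their images under a diffeomorphism that is close
to $\iota$ and changes $\cos\vf$ by a bounded factor. This makes no difference
below.} The growth lemma \eqref{eq:growth} is their standard consequence
\cite[Chapters~5 and~7]{CM}, \cite{CZ}, and for (H4) see \cite{DZ} and
\cite[Lemma~2.1]{CZZ}. Property (H5) is in \cite[Chapter~7]{CM}; see also
\cite[Proposition~2.2]{Ch08}.

\begin{defn}\label{def:adm}
A probability measure $\mu$ on $M$ is \emph{admissible} if $\mu(M')=1$ and
there are $C,\delta>0$ such that
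\begin{align}
\mu(A)&\le C\sup\{|A\cap W|:W\in\cW\}
&&\text{for all open }A,\label{eq:adm1}\\
\mu(A)&\ge C^{-1}\inf\{|A\cap W|:W\in\cW,\ |W|\ge\delta\}
&&\text{for all closed }A.\label{eq:adm2}
\end{align}
\end{defn}

Admissibility is preserved by multiplication with a density that is bounded
above and away from zero.

\begin{lemma}
The measures $\mu_0$ and $\mu_\bE$ are admissible.
\end{lemma}

\begin{proof}
For $\mu_0$, foliate $M$ by parallel segments from $\cW$ and apply Fubini's
theorem. For $\mu_\bE$, let $W$ be homogeneous and $\vartheta^n\le|W|$. By
(H3), $|W\cap T^{-n}A|$ is comparable to
$\sum_V|T^{-n}V|\,|A\cap V|/|V|$. By \eqref{eq:growth} this is at most
$C|W|\sup_V|A\cap V|$. Again by \eqref{eq:growth}, the curves shorter than
$\delta=1/(4C_1)$ have preimages of total length at most $|W|/2$. So the sum is
at least $c|W|\inf_{|V|\ge\delta}|A\cap V|$.

Integrate these bounds over a foliation by homogeneous segments, using only the
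central strip for the lower bound. By Fatou's lemma,
$\limsup_n\mu_0(T^{-n}A)$ obeys the bound \eqref{eq:adm1}, and
$\liminf_n\mu_0(T^{-n}A)$ obeys \eqref{eq:adm2}. Now use (H4) and the
portmanteau theorem.
\end{proof}

\subsection{Geometry of the cells}

The following lemma is proved in Appendix~\ref{app}. The functions $\omega_j$
measure the clearance between a flight and the scatterers that it nearly
grazes.

\begin{lemma}\label{lem:flight}
Let $P$ be a cell.
\begin{itemize}
\item[(a)] $T$, $s$, $\tau$ and $\Delta$ extend continuously to $\overline P$.
There is a continuous matrix function $A$ on $\overline P$, with strictly
positive entries, such that on $P$
\begin{equation}\label{eq:DT}
DT(x)=-\frac{A(x)}{\cos\vf(Tx)},\qquad
DT(x)^{-1}=-\frac{e^{s(x)}\operatorname{adj}A(x)}{\cos\vf(x)} .
\end{equation}
\item[(b)] Each $x_*\in\overline P$ has a convex neighborhood $U$ in $M$ such
that
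\[
P\cap U=\{z\in U\setminus\cS_0:\omega_j(z)>0\text{ for all }j\}.
\]
Here the $\omega_j$ are finitely many functions (possibly none) of bounded
$C^2$ norm that vanish at $x_*$. On $U$, the two partial derivatives of each
$\omega_j$ have the same sign and are bounded away from zero, and
\begin{equation}\label{eq:wedge}
|\det(\nabla\omega_j,\nabla\omega_{j'})|\ge c\cos\vf\qquad(j\ne j').
\end{equation}
\item[(c)] There is $c_1>0$ with the following property. If $x\in\overline P$
and $\cos\vf(Tx)\ge\eta>0$, then there is a $C^2$ map $T_P$ on $B(x,c_1\eta^2)$
that agrees with $T$ on $P$, with $\|DT_P\|\le C\eta^{-1}$ and
$\|D^2T_P\|\le C\eta^{-3}$.
\item[(d)] Suppose that $x\in P$, that $y$ lies in some cell, that
$|x-y|\le c_1\eta^2$, and that $\cos\vf(Tx),\cos\vf(Ty)\ge\eta$. Then $y\in P$
and $|Tx-Ty|\le C|x-y|/\eta$.
\item[(e)] If $x_*,Tx_*\notin\cS_0$ in (b), then at $x_*$ we have
$d\omega_j=\pm\big(\alpha_j\,dr-\alpha_j'\,d(r\circ T_P)\big)$ with
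$\alpha_j,\alpha'_j>0$.
\end{itemize}
Items (b) and (d) also hold for $T^{-1}$ and the sets $TP$, except that the two
partial derivatives in (b) have opposite signs.
\end{lemma}

Call a vector $(v_1,v_2)$ \emph{increasing} if $v_1v_2\ge0$ and
\emph{decreasing} if $v_1v_2\le0$. For nearby $x,y\in M$, let $R(x,y)$ be the
closed rectangle with sides parallel to the axes and opposite corners $x$ and
$y$. For a small constant $c_0<1/2$ put
\[
R^*(x,y)=R(x,y)\cup\Big(B\big(\tfrac{x+y}2,c_0|x-y|\big)\setminus\cS_0\Big)
\subset B(x,|x-y|).
\]
The next lemma is a form of the classical monotonicity of singularity curves
\cite[Chapter~4]{CM}.

\begin{lemma}\label{lem:convex}
There are $\rho,c_0>0$ with the following property. If $x,y$ lie in a cell $P$,
$|x-y|<\rho$ and $y-x$ is increasing, then $Ty-Tx$ is increasing and
\[
R^*(x,y)\subset P,\qquad TR^*(x,y)\subset R(Tx,Ty).
\]
The same holds for $T^{-1}$, the sets $TP$ and decreasing vectors.
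\end{lemma}

\begin{proof}
Cover each $\overline P$ by finitely many of the neighborhoods $U$. Choose
$\rho<1$ so that each $B(x,\rho)$ with $x\in\overline P$ lies in one of them,
and so that $T(P\cap B(x,\rho))$ lies in a small coordinate disc.

We may assume that $y-x$ is in the first quadrant. For $z\in R^*(x,y)$, the
directions of the broken line from $x$ through $z$ to $y$ are within an angle
$O(c_0)$ of this quadrant. If $c_0$ is small, each $\omega_j$ is monotone along
the broken line. It is positive at both ends, so the line lies in $P$. By
\eqref{eq:DT}, both coordinates of $T$ decrease along the line. The proof for
$T^{-1}$ is the same.
\end{proof}

\begin{lemma}\label{lem:psi}
\begin{itemize}
\item[(a)] There is a continuous $\psi:X\to(-\infty,\infty]$, equal to
$-\log\cos\vf(x_1)$ plus a bounded function, such that
\[
\|DT^n(z)v\|\asymp\|DT^n(z)\|\asymp e^{S_n\psi(\bz)}
\]
for all $z\notin\cS_n$, all $n$-lifts $\bz$ of $z$ and all increasing unit
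vectors $v$. Also $\|DT^{-n}v\|\asymp\|DT^{-n}\|$ for decreasing unit vectors.
The implied constants do not depend on $n$.
\item[(b)] If $D_k(\bx,\by)<\rho$ for $|k|\le n$, then
$|x_0-y_0|\le C\Lambda^{-n}$.
\end{itemize}
\end{lemma}

\begin{proof}
The entries of $A$ lie in a compact subset of $(0,\infty)$, so these matrices
contract the Hilbert metric of the quadrant $\R^2_+$ uniformly. The cones
$A(x_{-1})\cdots A(x_{-n})\R_+^2$ therefore shrink to a ray, whose unit vector
$v(\bx)$ is continuous in $\bx$. Put
\[
\psi(\bx)=\log\|A(x_0)v(\bx)\|-\log\cos\vf(x_1).
\]
Then $\|DT^n(z)v(\bz)\|=e^{S_n\psi(\bz)}$. The two columns of any product of
the matrices $A$ are comparable, so the product stretches all unit vectors in
$\R^2_+$ by comparable amounts. The same applies to the adjugates after
conjugation by $\operatorname{diag}(1,-1)$. This proves (a).

In (b) we may assume by density that $\bx,\by\in M'$. Suppose $y_0-x_0$ is
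increasing. By Lemma~\ref{lem:convex}, $T^n$ maps the segment from $x_0$ to
$y_0$ smoothly onto a monotone curve of length at most $2\rho$. Now apply (a)
and (H1). If $y_0-x_0$ is decreasing, use $T^{-n}$ instead.
\end{proof}

By (b), $\sigma$ is expansive. Hence $h$ is bounded and upper semicontinuous on
$\Inv(X)$ \cite[Chapters~7 and~8]{Wa}. The function $\chi$ is lower
semicontinuous, and both $h$ and $\chi$ are affine. So $I$ is convex and lower
semicontinuous.

\section{Connecting Short Curves}\label{sec:connect}

Set $\delta_*=1/(40C_1^2)$. We now show that curves of length $\delta$ can be
connected at a cost polynomial in $\delta$. As in \cite{Ch01}, the growth lemma
brings the curves to a fixed scale, at which $T$ can be compared with $T_0$.

\begin{proposition}\label{prop:connect}
If $\ve_0$ is small, there is $C_*\ge2$ such that for every small $\delta>0$
there are integers $n_1(\delta),n_2(\delta)\le C_*|\log\delta|$ with the
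following properties. Let $W\in\cW$ and $|W|\ge\delta$.
\begin{itemize}
\item[(a)] $W$ has a subcurve on which $T^{n_1}$ is smooth with
$J_WT^{n_1}\le\delta^{-C_*}$, and whose image has length at least $\delta_*$.
\item[(b)] If $V$ is a stable curve with $|V|\ge\delta$, there is a point $x$
in the middle third of $W$ such that $T^{n_2}x\in V$. Moreover $T^{n_2}$ is
smooth on $B(x,\delta^{C_*})$, with $\|DT^{n_2}\|\le\delta^{-C_*}$ there.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: growth.} By Lemma~\ref{lem:convex}, a curve in $\cW$ shorter than
$\rho$ meets each cell in a connected set. So $T$ cuts any curve in $\cW$ into
a bounded number of pieces, and the total length of its $n$th image is at most
$C^n$ for $n\ge1$.

Let $W_0$ be homogeneous and $\vartheta^n\le|W_0|$. By (H3), the points mapped
within arclength $\delta_*$ of an end of an element of $\cG_n(W_0)$ have
measure at most $4C_1^2\delta_*|W_0|=|W_0|/10$. Apply Markov's inequality to
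$J_{W_0}T^n$, followed by the distortion bound. We obtain a set
$Z_n(W_0)\subset W_0$ of measure at least $0.8|W_0|$ with this property. For
$z\in Z_n(W_0)$, the element of $\cG_n(W_0)$ containing $T^nz$ extends more than
$\delta_*$ on each side of $T^nz$, and $J_{W_0}T^n\le C^n/|W_0|$ on its
preimage.

Now let $|W|\ge\delta/2$. On the middle third of $W$ we have
$\cos\vf\ge c\delta$, so this third meets $O(\delta^{-1/2})$ homogeneity
strips. It therefore contains a homogeneous curve $W_0$ of length $\delta^2$.
With $n_1=\lceil2\log\delta/\log\vartheta\rceil$, we get a curve
$W_1\in\cG_{n_1}(W_0)$ of length at least $\delta_*$, on whose preimage the
Jacobian is at most $\delta^{-C}$. This proves (a). For (b), construct $W_1'$
in the same way from $W'=iV$.

\emph{Step 2: crossing.} There is a uniform $t_*>0$ with the following
property. If a curve in $\cW$ and a stable curve each extend $\delta_*/4$ on
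both sides of marked points, and the marked points are less than $3t_*$ apart,
then the curves intersect. This holds because their slopes have opposite signs
and are bounded away from $0$ and $\infty$.

Choose a uniform $n_0$ with $\vartheta^{n_0}\le\delta_*$, so large that the
error in (H5) is below $0.05$ for curves of length at least $\delta_*$ and for
$t_*^{-1}$-Lipschitz functions $g:M\to[0,1]$. The singular set of $T_0^{n_0}$
consists of $\cS_0$ and finitely many decreasing curves \cite[Chapter~4]{CM}.
Its $t$-neighborhood therefore has measure $O(t)$ on each curve in $\cW$.
Outside this neighborhood, $T^{n_0}\to T_0^{n_0}$ uniformly as $\ve\to0$, by
continuous dependence in \eqref{eq:ode}. We can thus fix $\ve_0$ so that, for
all these curves and functions, replacing $T_0$ by $T$ changes the average by
less than $0.05$.

Let $N$ be the open $t_*$-neighborhood of $T^{n_0}Z_{n_0}(W_1)$, and take
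\[
g=\max\{0,\,1-t_*^{-1}\operatorname{dist}(\cdot,T^{n_0}Z_{n_0}(W_1))\}.
\]
We find $\mu_0(N)\ge\mu_0(g)\ge0.7$. The corresponding set $N'$ for $W_1'$
satisfies $\mu_0(iN')\ge0.6$, because $J_{\mu_0}i=1+O(\ve)$. Hence
$N\cap iN'\ne\emptyset$.

Put $n=n_1+n_0$. By the choice of $t_*$, there are points $x\in W$ and
$x'\in W'$ with $T^nx=iT^nx'$. Consequently $T^{2n}x=ix'\in V$. Each of $x,x'$
lies on an arc of the respective middle third, on which $T^n$ is smooth with
Jacobian at most $D=\delta^{-C}$. The image of this arc extends $\delta_*/2$ on
both sides of the image of the point.

\emph{Step 3: from arcs to discs.} On the arc through $x$, (H1) and
Lemma~\ref{lem:psi}(a) give $J_WT^k\le CD$ for $k\le n$. Take points $y,y'$ on
the arc at distance $c/D$ on either side of $x$, with $c$ so small that
$|T^ky-T^ky'|<\rho$ for $k\le n$. By Lemma~\ref{lem:convex}, $T^n$ is smooth on
$R(y,y')$, and for $z$ in this rectangle
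\[
\cos\vf(T^kz)\ge\min\{\cos\vf(T^ky),\cos\vf(T^ky')\}
\ge\cos\vf(T^ky)\cos\vf(T^ky').
\]
By \eqref{eq:DT}, $\prod_{k=1}^n\cos\vf(T^ky)^{-1}\le C^nD$, and likewise for
$y'$. Since also $\cos\vf(z)\ge c\delta$, both $\|DT^n(z)\|$ and
$\|DT^n(z)^{-1}\|$ are at most $C^nD^2/\delta\le\delta^{-C}$.

The rectangle contains a disc of radius $c/D$ about $x$. After increasing $C$,
it follows that $T^n$ is smooth on $B(x,\delta^C)$ and $T^{-n}$ is smooth on
$B(T^nx,\delta^C)$, both with derivative at most $\delta^{-C}$. The same holds
for $x'$. Writing $T^{2n}=(iT^{-n}i)\circ T^n$ near $x$ proves (b), with
$n_2=2n$.
\end{proof}

No further condition on $\ve_0$ will be imposed.

\section{Proof of Theorem~\ref{thm:ldp}}\label{sec:ldp}

We shall use the following consequence of uniform continuity. Given a
continuous $f:X\to\R^l$ and $\gamma>0$, for all small $\beta$ and all large
$n$,
\begin{equation}\label{eq:uc}
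\max_{0\le k<n}D_k(\bx,\bz)\le2\beta\quad\Longrightarrow\quad
|S_nf(\bx)-S_nf(\bz)|\le\gamma n .
\end{equation}

\subsection{The upper bound}

Let $f\in C(X)$ and $\gamma>0$, and put $\psi_L=\min\{\psi,L\}$. Take a small
$\beta<\rho/2$ for which \eqref{eq:uc} holds for $f$ and $\psi_L$. For
$\bx\in X$ consider the open set
\[
A_n(\bx)=\{z\in M:T^kz\in P_k\text{ and }|T^kz-x_k|<\beta
\text{ for }0\le k\le n\}.
\]
Let $W\in\cW$ and $y,y'\in W\cap A_n(\bx)$. The arc of $W$ between $y$ and $y'$
lies in $R(y,y')$. By Lemma~\ref{lem:convex}, its $k$th image lies in
$P_k\cap B(x_k,2\beta)$ for $k\le n$. Its $n$th image has bounded length, so by
Lemma~\ref{lem:psi}(a) the arc has length at most
$Ce^{-S_n\psi_L(\bx)+\gamma n}$. By \eqref{eq:adm1}, $\mu(A_n(\bx))$ obeys a
bound of the same form.

Let $E_n\subset X$ be a maximal set whose distinct points satisfy
$\max_{0\le k\le n}D_k\ge\beta$. The sets $A_n(\bx)$ with $\bx\in E_n$ cover
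$M'$, so
\[
\mu(e^{S_nf})\le Ce^{2\gamma n}\sum_{\bx\in E_n}e^{S_n(f-\psi_L)(\bx)} .
\]
The growth rate of the last sum is at most the topological pressure of
$f-\psi_L$. By the variational principle \cite[Theorem~9.10]{Wa}, this pressure
is $\max_{\Inv(X)}\{h(\nu)+\nu(f-\psi_L)\}$. As $L\to\infty$, these upper
semicontinuous functions of $\nu$ decrease on a compact set, so their maxima
converge to the maximum of the limit. Hence
\[
\limsup_{n\to\infty}\frac1n\log\mu(e^{S_nf})\le\max_\nu\{\nu(f)-I(\nu)\}.
\]
By \cite[Theorem~4.5.3]{DZe}, the large deviation upper bound holds on compact
sets, with the Legendre transform of the left side as rate function. This
transform is at least $I$, since $I$ is convex and lower semicontinuous. As
$\Prob(X)$ is compact, the upper bound follows.

\subsection{The room between two orbits}

Fix a continuous $f:X\to\R^l$ and a small number
$0<\gamma<\frac1{20}\log\Lambda$. Let $0<\beta<\rho/2$. Say that $\by$ is
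\emph{close to $\bx$ on $[a,b]$} if their cells agree for $a\le k<b$ and
\[
|x_k-y_k|<\beta\cos\vf(x_k)\qquad(a\le k\le b).
\]
A point $z\notin\cS_m$ \emph{follows} $\bx$ if its $m$-lifts are close to $\bx$
on $[0,m]$.

We take $\beta$ so small that \eqref{eq:uc} holds. By \eqref{eq:DT} we may also
require that, at each step of two close orbits, corresponding entries of $DT$
differ by a factor of at most $e^\gamma$, and likewise for $DT^{-1}$. Because
of their sign patterns, no cancellation occurs in products of these matrices.
Therefore
\begin{equation}\label{eq:dist}
\text{along close orbits, the entries of $DT^{\pm n}$ agree up to a factor
$e^{\gamma n}$.}
\end{equation}

Given $m$, put $\eta=e^{-\gamma m}$. We call $(\bx,\by)\in X^2$ an
\emph{$m$-pair} if $\by$ is close to $\bx$ on $[0,m]$ and
\[
\cos\vf(x_k)>\eta\quad(0\le k\le m),\qquad
|x_0-y_0|>\eta^3,\qquad|x_m-y_m|>\eta^3 .
\]
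These are open conditions on $X^2$. They place no restriction on near misses.

\begin{lemma}\label{lem:disc}
Let $m$ be large and let $(\bx,\by)$ be an $m$-pair of points of $M'$. There
are an integer $0\le k<m$ and a disc $B$ of radius $t\in(0,1)$ with the
following properties. The maps $T^{-k}$ and $T^{m-k}$ are smooth on $B$, and
every point of $T^{-k}B$ follows $\bx$. Moreover, on $B$,
\begin{equation}\label{eq:room}
t\,\|DT^{m-k}v\|\ge\eta^{10},\qquad t\,\|DT^{-k}v'\|\ge\eta^{10}
\end{equation}
for all increasing unit vectors $v$ and decreasing unit vectors $v'$.
\end{lemma}

\begin{proof}
Write $d_j=|x_j-y_j|$. If $y_0-x_0$ were increasing, the proof of
Lemma~\ref{lem:psi}(b) would give $d_0\le C\Lambda^{-m}<\eta^3$. So it is
decreasing. Similarly $y_m-x_m$ is increasing. Choose $k$ such that $y_k-x_k$
is decreasing and $y_{k+1}-x_{k+1}$ is increasing. The same argument gives
$d_k\le C\Lambda^{-k}$ and $d_{k+1}\le C\Lambda^{-(m-k)}$. One of these two
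distances is thus at most $C\eta^{10}$, and by Lemma~\ref{lem:flight}(d) both
are at most $C\eta^9$. In particular
\[
0<d:=d_k\le\eta^5,\qquad d_{k+1}\le Cd/\eta .
\]

We first find a disc in the cell $P_k$ near the midpoint
$\bar x=(x_k+y_k)/2$. Put $v_0=y_k-x_k$, and let the functions $\omega_j$
describe $P_k$ on $B(x_k,\rho)$. All gradients below are evaluated at $x_k$.
Since $\omega_j$ is positive at $x_k$ and $y_k$, the sum of these two values is
at least the absolute value of their difference. Taylor's formula then gives
\[
\omega_j(\bar x+w)\ge\tfrac12|\nabla\omega_j\cdot v_0|
+\nabla\omega_j\cdot w-Cd^2\qquad(|w|\le\eta^3d).
\]
By \eqref{eq:wedge}, $|\nabla\omega_j\cdot v_0|\ge c\eta d$ for all $j$ with at
most one exception. For the nonexceptional indices, the right side is positive.
Let $w_0$ be the unit vector in the direction of the exceptional gradient, or
any unit vector if there is no exception. Put
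\[
t=\eta^3d/4,\qquad B=B(\bar x+2tw_0,\,t).
\]
On $B$ the exceptional function is at least $ct-Cd^2>0$. Hence
$B\subset P_k\cap R^*(x_k,y_k)$.

Next apply Taylor's formula to the map $T_{P_k}$ of Lemma~\ref{lem:flight}(c).
Within distance $d$ of $x_k$ the remainder is $O(d^2\eta^{-3})=O(\eta^2d)$.
Since $\|DT(x_k)^{\pm1}\|\le C/\eta$, we obtain
\[
d_{k+1}\ge c\eta d,\qquad
\big|Tz-\tfrac12(x_{k+1}+y_{k+1})\big|\le C\eta^2d\quad(z\in B).
\]
So $TB\subset R^*(x_{k+1},y_{k+1})$ for large $m$. Apply Lemma~\ref{lem:convex}
forward from time $k+1$ and backward from time $k$. It shows that the iterates
of $B$ visit the same cells as $\bx$, and that $T^{j-k}B\subset R^*(x_j,y_j)$
for $0\le j\le m$. Thus every point of $T^{-k}B$ follows $\bx$.

Finally, the segment from $x_k$ to $y_k$ stays close to $\bx$ in backward time,
and the segment from $x_{k+1}$ to $y_{k+1}$ does so in forward time. By
\eqref{eq:dist},
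\[
\eta^3<d_0\le\eta^{-1}\|DT^{-k}(x_k)\|\,d,\qquad
\eta^3<d_m\le C\eta^{-2}\|DT^{m-k-1}(x_{k+1})\|\,d .
\]
Use \eqref{eq:dist} once more, together with Lemma~\ref{lem:psi}(a) and the
bound $\|DTv\|\ge c$. Both left sides in \eqref{eq:room} are then at least
$c\eta^9$, which exceeds $\eta^{10}$ for large $m$.
\end{proof}

\subsection{Pairs with prescribed statistics}

\begin{lemma}\label{lem:pairs}
Let $\nu\in\Inv(X)$ be ergodic with $\chi(\nu)<\infty$. There is a constant
$C_\nu$, independent of $\gamma$, such that the following holds if $\beta$ is
small enough. For arbitrarily large $m$ there are at least
$e^{m(h(\nu)-C_\nu\gamma)}$ $m$-pairs $(\bx^\alpha,\by^\alpha)$ of points of
$M'$ satisfying
\begin{gather}
\big|\tfrac1mS_mf(\bx^\alpha)-\nu(f)\big|<\gamma,\qquad
\tfrac1mS_m\psi(\bx^\alpha)<\chi(\nu)+\gamma,\label{eq:stat}\\
\max_{0\le k<m}D_k(\bx^\alpha,\bx^{\alpha'})>2\beta\qquad(\alpha\ne\alpha').
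\label{eq:sep}
\end{gather}
\end{lemma}

\begin{proof}
All the conditions are open, so it suffices to find the pairs in $X$. Since
$\chi(\nu)<\infty$, the function $\log\cos\vf(x_0)$ is $\nu$-integrable.

\smallskip\noindent\emph{Case 1: $\nu$ has no atoms.}
Choose a finite partition $\cQ$ of $\widehat M$ into sets of diameter less than
$\rho$, whose boundaries are null for the marginal of $\nu$. We regard subsets
of $\widehat M$ as subsets of $X$ through the zeroth coordinate. By
Lemma~\ref{lem:psi}(b), $\cQ$ is a generator. Let $U_\beta$ be the set of points
within distance $2\beta$ of an element of $\cQ$ other than their own. Take
$\beta$ so small that $\nu(U_\beta)<\gamma$.

Let $\cQ_{a,b}(\bx)$ be the element of $\bigvee_{k=-a}^{b-1}\sigma^{-k}\cQ$
containing $\bx$. Let $H_j\ge0$ be the conditional information of $\cQ$ given
$\bigvee_{k=1}^j\sigma^{-k}\cQ$. By the martingale theorem, $H_j$ converges
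almost everywhere to a function with integral $h(\nu)$. So
$H=\inf_{j\ge L}H_j$ has integral greater than $h(\nu)-\gamma$ for some $L$,
and
\[
-\log\nu(\cQ_{a,b}(\bx))=\sum_{k=-a}^{b-1}H_{b-1-k}(\sigma^k\bx)
\ge\sum_{k=-a}^{b-1-L}H(\sigma^k\bx).
\]
Apply the ergodic theorem to $\sigma$ and $\sigma^{-1}$. For all large $N$ we
get a set $Y$ with $\nu(Y)>1/2$ such that, for $\bx\in Y$, $a,b\ge N$, $m=a+b$
and $\eta=e^{-\gamma m}$:
\begin{itemize}
\item[(i)] the averages of $f$, $\psi$ and $1_{U_\beta}$ over $-a\le k<b$
differ from their integrals by less than $\gamma$;
\item[(ii)] $\nu(\cQ_{a,b}(\bx))\le e^{-m(h(\nu)-2\gamma)}$;
\item[(iii)] $\cos\vf(x_k)>\eta$ for $-a-1\le k\le b+1$.
\end{itemize}
For (iii) we used that $\log\cos\vf(x_k)=o(|k|)$ almost surely.

Fix $\bx\in Y$ in the support of $\nu|_Y$. Let $Y^+$ be the set of points that
are close to $\bx$ on $[0,b]$ for every $b$. By Lemma~\ref{lem:psi}(b), the
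diameter of $\sigma^nY^+$ tends to zero. Since $\nu$ is invariant and has no
atoms, $\nu(Y^+)=0$. The analogous set $Y^-$ for the past is also null. The
points close to $\bx$ on $[-N,N]$ form a neighborhood of $\bx$, so one of them,
say $\by$, belongs to $Y\setminus(Y^+\cup Y^-)$.

Let $[-a,b]\supset[-N,N]$ be the maximal interval on which $\by$ is close to
$\bx$. Suppose that $|x_b-y_b|\le\eta^3$. Both points satisfy (iii), so
Lemma~\ref{lem:flight}(d) applies to approximating orbits in $M'$. It shows that
the cells at time $b$ agree and that
$|x_{b+1}-y_{b+1}|\le C\eta^2<\beta\eta$, provided $N$ is large. This
contradicts maximality. The same reasoning applies at time $-a$. Hence
$(\sigma^{-a}\bx,\sigma^{-a}\by)$ is an $m$-pair.

Let $Y_{a,b}$ be the set of $\bx\in Y$ such that $\sigma^{-a}\bx$ is the first
member of some $(a+b)$-pair. These sets are relatively open in $Y$, and those
with $a,b\ge N$ cover almost all of $Y$. For large $N$ we have
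$\sum_{a,b\ge N}(a+b)^{-3}<1/2$. So $\nu(Y_{a,b})\ge m^{-3}$ for some
$a,b\ge N$, where $m=a+b$.

Take a maximal set $E\subset Y_{a,b}$ whose distinct points satisfy
$\max_{-a\le k<b}D_k>2\beta$. Every point of $Y_{a,b}$ stays within $2\beta$ of
some $\bx\in E$ on this interval. Its $\cQ$-name can differ from that of $\bx$
only when $\sigma^k\bx\in U_\beta$, which happens at most $2\gamma m$ times. By
(ii),
\[
m^{-3}\le\#E\,(\#\cQ)^{2\gamma m}e^{-m(h(\nu)-2\gamma)} .
\]
The points of $\sigma^{-a}E$, with their partners, are the required pairs.

\smallskip\noindent\emph{Case 2: $\nu$ is carried by a periodic orbit.}
Now $h(\nu)=0$ and one pair suffices. Let $\bx$ be a point of the orbit, and
let $n$ be an even period. No $x_k$ lies in $\cS_0$, but the flights may graze
other scatterers. We show that all these grazings can be avoided by one
displacement.

Each $T_{P_k}$ is a diffeomorphism near $x_k$. Let $\omega_{k,j}$ be the
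functions of Lemma~\ref{lem:flight}(b) at $x_k\in\overline{P_k}$. Consider
sequences with $z_{k+1}=T_{P_k}z_k$, as long as they remain in small fixed
neighborhoods of the points $x_k$. Such a sequence is an orbit of $T$ through
the cells $P_k$ exactly when all $\omega_{k,j}(z_k)$ are positive. Put
\[
b_k=(-1)^k\big(r(z_k)-r(x_k)\big).
\]
Since $A$ has positive entries, $(b_k,b_{k+1})$ are local coordinates for
$z_k$. By Lemma~\ref{lem:flight}(e), both partial derivatives of $\omega_{k,j}$
in these coordinates have the same sign $\varsigma_{k,j}=\pm1$. This sign is
$n$-periodic in $k$. The sign patterns in \eqref{eq:DT} give the following when
$z_0\ne x_0$:
\begin{itemize}
\item if $z_0-x_0$ is increasing, then $b_1,b_2,\dots$ are nonzero and have a
common sign;
\item if $z_0-x_0$ is decreasing, then the same is true of
$b_{-1},b_{-2},\dots$.
\end{itemize}
In both cases the common sign is that of $b_0$ if $b_0\ne0$.

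Because $\bx\in X$, there is $z_0\in M'$ with $z_0\ne x_0$ whose orbit visits
the cells $P_k$, arbitrarily near $x_k$, for $|k|\le n+1$. One of the two
alternatives applies to it over a full period. Since
$\omega_{k,j}(z_k)>0=\omega_{k,j}(x_k)$, all the signs $\varsigma_{k,j}$ have a
common value $\varsigma$. If there are no functions $\omega_{k,j}$, put
$\varsigma=1$.

Now start from $y_0=x_0+(\varsigma t,0)$ with $t>0$ small. This displacement is
both increasing and decreasing, so $\varsigma b_k>0$ in both directions of
time. Hence $(y_k)$ is a true orbit as long as it remains in the chosen
neighborhoods. The same holds for every point of the segment $(x_0,y_0]$, whose
iterates lie in $R(x_k,y_k)$. By (H1) and Lemma~\ref{lem:psi}(a),
$|y_k-x_k|\ge c\Lambda^{|k|}t$ during this time.

Thus, for small $\beta$, the maximal interval $[-a,b]$ about $0$ on which
$|y_k-x_k|<\beta\cos\vf(x_k)$ is finite. At its endpoints the distance is at
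least $c\beta$, with $c$ depending on $\bx$ but not on $t$. As $t\to0$, the
length $m=a+b$ tends to infinity. So for small $t$, the point $\sigma^{-a}\bx$
and an $m$-lift of $y_{-a}$ form an $m$-pair satisfying \eqref{eq:stat}.
\end{proof}

\subsection{The lower bound}

The next lemma produces orbit segments that begin and end on curves of length
at least $\delta_*$, and can therefore be concatenated freely.

\begin{lemma}\label{lem:block}
Let $\nu$ be ergodic with $\chi(\nu)<\infty$, let $f:X\to\R^l$ be continuous,
and let $\gamma'>0$. There is $n\ge1$ such that every $W\in\cW$ with
$|W|\ge\delta_*$ contains finitely many disjoint subcurves $W_\alpha$ with the
following properties:
\begin{itemize}
\item[(a)] $T^n$ is smooth on $W_\alpha$ and $|T^nW_\alpha|\ge\delta_*$;
\item[(b)] $|S_nf(\bz)-n\nu(f)|<\gamma'n$ for every $n$-lift $\bz$ of a point
of $W_\alpha$;
\item[(c)] $\sum_\alpha(\sup_{W_\alpha}J_WT^n)^{-1}\ge e^{-n(I(\nu)+\gamma')}$.
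\end{itemize}
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\nu$ and $f$, but not on $\gamma$, $m$
or $W$. Take the pairs of Lemma~\ref{lem:pairs} with $m$ large, and put
\[
\delta=\eta^{11},\qquad\delta'=\delta^{C_*+1},\qquad
n=n_2(\delta)+m+n_1(\delta').
\]
Then $m\le n\le(1+C\gamma)m$. We write $n_2=n_2(\delta)$.

Fix $\alpha$, and let $k$, $B$ and $t$ be given by Lemma~\ref{lem:disc}. The
concentric disc $\frac12B$ contains a stable curve of length at least $t/8$. By
\eqref{eq:room}, its image $V$ under $T^{-k}$ is a stable curve of length at
least $\delta$. Apply Proposition~\ref{prop:connect}(b) to $W$ and $V$. Let
$W^1$ be an arc of $W$ of length $\delta^{C_*}$ starting at the resulting point
$x$. Then $T^{n_2}W^1$ starts in $T^{-k}(\frac12B)$ and has length at least
$c\delta^{C_*}$.

Let $W^2$ be the maximal initial arc of $T^{n_2}W^1$ contained in $T^{-k}B$.
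Either $W^2=T^{n_2}W^1$, or $T^kW^2$ joins $\frac12B$ to $\partial B$. In both
cases $|T^kW^2|\ge ct\delta^{C_*}$. By \eqref{eq:room},
\[
|T^mW^2|\ge c\eta^{10}\delta^{C_*}\ge\delta'.
\]
Apply Proposition~\ref{prop:connect}(a) to $T^mW^2$ at scale $\delta'$, and let
$W_\alpha\subset W$ be the preimage of the resulting subcurve. This gives (a).

Every point of $T^{n_2}W_\alpha$ follows $\bx^\alpha$. So the curves $W_\alpha$
are disjoint by \eqref{eq:sep}. By \eqref{eq:uc} and \eqref{eq:stat}, we have
$|S_nf-n\nu(f)|\le C\gamma n$ on their lifts. By \eqref{eq:dist} and
\eqref{eq:stat},
\[
\sup_{W_\alpha}J_WT^n\le
\delta^{-C_*}\cdot Ce^{m(\chi(\nu)+2\gamma)}\cdot(\delta')^{-C_*}
\le e^{m(\chi(\nu)+C\gamma)} .
\]
There are at least $e^{m(h(\nu)-C_\nu\gamma)}$ indices $\alpha$. Taking
$\gamma$ small proves (b) and (c).
\end{proof}

Let $O\subset\Prob(X)$ be open, and let $\nu\in O$ satisfy $I(\nu)<\infty$.
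There is a continuous $f:X\to\R^l$ such that, for all small $\gamma'$, the set
$O$ contains every $\nu'$ with $|\nu'(f)-\nu(f)|\le2\gamma'$.

The vector $(\nu(f),I(\nu))\in\R^{l+1}$ is the average of the corresponding
vectors of the ergodic components of $\nu$ \cite[Theorem~8.4]{Wa}. Almost all
of these components have finite exponent. In finite dimensions, the mean of an
integrable random vector lies in the convex hull of any set that contains it
almost surely. So there are finitely many ergodic $\nu_j$ with finite exponent,
and weights $p_j>0$ summing to one, such that
\[
\sum_jp_j\nu_j(f)=\nu(f),\qquad\sum_jp_jI(\nu_j)=I(\nu).
\]
Let $N_j$ be the time given by Lemma~\ref{lem:block} for $\nu_j$.

Let $\delta$ be as in \eqref{eq:adm2}; we may assume it is small. Let $W\in\cW$
have length at least $\delta$, and let $n$ be large. First apply
Proposition~\ref{prop:connect}(a) to $W$. Then, for each $j$ in turn, apply
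Lemma~\ref{lem:block} for $\nu_j$ to all the curves obtained so far, and repeat
this $\lfloor p_j(n-n_1(\delta))/N_j\rfloor$ times. The total time is $n'$,
where $0\le n-n'\le C$.

Multiplying the bounds (c), we see that the surviving points of $W$ have
measure at least $c\,e^{-n(I(\nu)+\gamma')}$, with $c$ independent of $n$ and
$W$. By (b), all their $n'$-lifts satisfy $|\frac1nS_nf-\nu(f)|<2\gamma'$ once
$n$ is large.

Let $A_n$ be the closure in $M$ of
\[
A_n'=\{z\in M':|\tfrac1nS_nf(z)-\nu(f)|\le2\gamma'\}.
\]
If points of $M'$ converge to a surviving point, then all their limit points in
$X$ are $n'$-lifts of it. So every surviving point belongs to $A_n$. The
inclusion $M'\to X$ is continuous, so $A_n\cap M'=A_n'$. By \eqref{eq:adm2},
\[
\mu(\cE_n\in O)\ge\mu(A_n')=\mu(A_n)\ge c\,e^{-n(I(\nu)+\gamma')} .
\]
Letting $n\to\infty$ and then $\gamma'\to0$ proves the lower bound. With
$O=\Prob(X)$ it also gives $I\ge0$. This completes the proof of
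Theorem~\ref{thm:ldp}.\qed

\section{Proofs of Theorems~\ref{thm:ft} and~\ref{thm:flow}}\label{sec:ft}

We pass from a symmetry of $I$ to the scalar fluctuation relations in the same
way as for continuous chaotic maps; see \cite{CJPS}.

\begin{proof}[Proof of Theorem~\ref{thm:ft}]
Let $x\in M'$ and differentiate $T^n\circ i\circ T^n=i$. A $2\times2$ matrix
and its adjugate have the same norm, so
\[
\|DT^n(iT^nx)\|\asymp\|DT^n(x)^{-1}\|
=\|DT^n(x)\|\,e^{S_ns(x)}\frac{\cos\vf(T^nx)}{\cos\vf(x)} .
\]
Put $w(\bx)=-\log\cos\vf(x_0)$. By Lemma~\ref{lem:psi}(a),
\[
S_n\psi\circ i\circ\sigma^n+w\circ\sigma^n=S_n\psi+w+S_ns+O(1).
\]
Apart from the error term, both sides are continuous with values in
$(-\infty,\infty]$. So the relation extends from $M'$ to $X$.

If $\chi(\nu)<\infty$, then $w$ is integrable. Integrating, dividing by $n$ and
letting $n\to\infty$ gives $\chi(i_*\nu)=\chi(\nu)+\nu(s)$. Since $i$ is an
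involution, the two exponents are finite or infinite together. Also
$h(i_*\nu)=h(\nu)$, because $i$ conjugates $\sigma$ to $\sigma^{-1}$. This
proves (1). Applying (1) twice shows that
\begin{equation}\label{eq:odd}
(i_*\nu)(s)=-\nu(s)\qquad\text{whenever }I(\nu)<\infty .
\end{equation}

The function $\nu\mapsto\nu(s)$ is continuous and bounded. Varadhan's lemma
\cite[Theorem~4.3.1]{DZe} and Theorem~\ref{thm:ldp} therefore give
$e_\mu(a)=\max_\nu\{-a\nu(s)-I(\nu)\}$ for every real $a$. Replacing $\nu$ by
$i_*\nu$ turns the expression in braces into $-(1-a)\nu(s)-I(\nu)$. This proves
(2).

The same substitution gives $I_s(-z)=I_s(z)+z$. So the convex function $I_s$ is
finite, and hence continuous, on $(-z_*,z_*)$, and it is infinite outside
$[-z_*,z_*]$. If $|z|+\delta<z_*$, the upper and lower bounds for the interval
$[z-\delta,z+\delta]$ coincide, and likewise for its reflection. The left side
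of \eqref{eq:ratio} is then $I_s(-z)-I_s(z)=z$. The last assertion follows from
the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
For a point of $\Omega$, let $x\in M$ be its most recent collision, and let
$N_t$ be the number of collisions in $(0,t]$. The law of $x$ has a density
bounded above and away from zero with respect to $\mu_0$ or $\mu_\bE$, so it is
admissible. Almost surely $|S_{N_t}\tau(x)-t|\le C$.

Let $g:X\to\R^l$ be continuous and suppose $Y_t=S_{N_t}g(x)+O(1)$. We claim
that $Y_t/t$ satisfies the large deviation principle with rate function
$\tilde I_g$. The sublevel sets of $\tilde I_g$ are continuous images of
compact sets, so it is lower semicontinuous. Its convexity follows by mixing
two measures $\nu_0,\nu_1$ with weights proportional to $(1-p)/\nu_0(\tau)$ and
$p/\nu_1(\tau)$.

For the lower bound, take $\nu$ with $I(\nu)<\infty$ and put
$n=\lfloor t/\nu(\tau)\rfloor$. Suppose that $S_ng/n$ and $S_n\tau/n$ are
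within $\gamma$ of $\nu(g)$ and $\nu(\tau)$. Then for large $t$ we have
$N_t=n+O(\gamma t)$, and so $Y_t/t=\nu(g)/\nu(\tau)+O(\gamma)$. By
Theorem~\ref{thm:ldp}, this event has probability at least
$\exp(-tI(\nu)/\nu(\tau)-o(t))$.

For the upper bound, let $F\subset\R^l$ be closed and let $F_\gamma$ be its
closed $\gamma$-neighborhood. Suppose $0<b<\inf_{F_\gamma}\tilde I_g$. Cover
the range of $\tau$ by finitely many intervals $[t_j,t_j+\gamma]$ with
$t_j\ge\tau_*$. If $Y_t/t\in F$ and $t$ is large, then for $n=N_t$ and some $j$
we have $n(t_j+\gamma)\ge t-C$ and
\[
\cE_n(x)\in\{\nu:\nu(\tau)\in[t_j,t_j+\gamma],\ \nu(g)/\nu(\tau)\in F_\gamma\}.
\]
The infimum of $I$ on this closed set exceeds $bt_j$. So each choice of $(n,j)$
contributes a probability of at most $e^{-nbt_j}\le e^{-b(t-C)(1-C\gamma)}$.
There are $O(t)$ choices. Letting $t\to\infty$ and then $\gamma\to0$ proves the
claim.

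Use as coordinates on $\Omega$ the last collision and the time since it. In
these coordinates, $dq\,d\theta$ has a density bounded above and away from zero
with respect to $d\mu_0\,dt$. Hence $\Sigma_t=S_{N_t}s(x)+O(1)$, and the claim
applies with $g=s$. Since $\tau\circ i\circ T=\tau$, we have
$(i_*\nu)(\tau)=\nu(\tau)$. The symmetry of $\tilde I_s$ now follows from
Theorem~\ref{thm:ft}(1) and \eqref{eq:odd}. The statement about ratios follows
as before.

For a constant field, $\kappa=\mathbf e\cdot\bv^\perp$ and
$\partial_\theta\kappa=-\mathbf e\cdot\bv$. Formula \eqref{eq:s} below then
gives $s=\mathbf e\cdot\Delta$. Moreover $\int_0^tp=S_{N_t}\Delta(x)+O(1)$ and
$\Delta\circ i\circ T=-\Delta$. Item (2) follows from the claim and
Theorem~\ref{thm:ft}(1).
\end{proof}

\appendix

\section{Estimates for a Single Flight}\label{app}

We prove Lemma~\ref{lem:flight}. The derivative formulas are standard
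\cite{CM,Ch01,CZZ}. We derive them here because we also need their values in
the middle of a flight.

Work in the plane. Let $\ell_0$ be the least distance between two lifted
scatterers, and let $L-1$ bound the length of a flight. Extend $\kappa$ into
the scatterers as a $C^2$ function with $C^1$ norm $O(\ve)$. For $z\in M$ and
$0\le u\le L$, let $q(z,u)$ be the solution of \eqref{eq:ode} starting from
$z$, with all scatterers ignored.

\subsection{Variations of a trajectory}

Write a variation as $\delta q=\lambda\bv+\xi\bv^\perp$, and put
$\zeta=\delta\theta-\kappa\lambda$. Differentiating \eqref{eq:ode} gives
\begin{equation}\label{eq:jacobi}
\xi'=\zeta,\qquad
\zeta'=(\nabla_q\kappa\cdot\bv^\perp-\kappa^2)\,\xi+\partial_\theta\kappa\,\zeta .
\end{equation}
With the usual orientation conventions, and up to a common sign,
\begin{equation}\label{eq:prop}
\begin{pmatrix}\xi(u)\\ \zeta(u)\end{pmatrix}
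=\left[\begin{pmatrix}1&u\\0&1\end{pmatrix}+O(\ve)\right]
\begin{pmatrix}\xi(0)\\ \zeta(0)\end{pmatrix},\qquad
\begin{pmatrix}\xi(0)\\ \zeta(0)\end{pmatrix}
=\begin{pmatrix}\cos\vf&0\\ \cK+O(\ve)&1\end{pmatrix}
\begin{pmatrix}dr\\ d\vf\end{pmatrix}.
\end{equation}
For $u\ge\ell_0/2$ and small $\ve$, both coefficients of the linear form
\begin{equation}\label{eq:xi}
\xi(u)=(\cos\vf+u\cK+O(\ve))\,dr+(u+O(\ve))\,d\vf
\end{equation}
are positive, and are uniformly bounded above and away from zero. The same is
true of $\zeta(u)$. If the flight has length $\ell$ and ends at
$T_\bF z=(r_1,\vf_1)$, then
\begin{equation}\label{eq:land}
-\cos\vf_1\,dr_1=\xi(\ell),\qquad
-\cos\vf_1\,d\vf_1=(\cK(r_1)+O(\ve))\,\xi(\ell)+\cos\vf_1\,\zeta(\ell).
\end{equation}
Taking determinants, and using Liouville's formula in \eqref{eq:jacobi}, we get
$\det DT=e^{-s}\cos\vf/(\cos\vf\circ T)$, where
\begin{equation}\label{eq:s}
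s=-\int_0^\ell\partial_\theta\kappa\,du-\log J_{\mu_0}\bG\circ T_\bF .
\end{equation}

\subsection{Clearance functions}

Only finitely many lifted scatterers $\Gamma$ are within reach. For each of
them, choose a $C^2$ function $f_\Gamma$ on $\R^2$ with positive definite
Hessian and $\Gamma=\{f_\Gamma\le0\}$. For example, take the square of the
Minkowski gauge minus one, smoothed near its center. Along a trajectory,
\[
\partial_u^2f_\Gamma(q(z,u))
=D^2f_\Gamma(\bv,\bv)+\kappa\,\nabla f_\Gamma\cdot\bv^\perp\ge c>0
\]
if $\ve$ is small. In particular, a trajectory does not return to the lifted
scatterer from which it starts. Put
\[
\omega_\Gamma(z)=\min_{0\le u\le L}f_\Gamma(q(z,u)).
\]
Suppose that the trajectory of $x_*$ is tangent to $\Gamma$ at some
$u\in(0,L)$. Near $x_*$, the minimizer $u_\Gamma(z)$ is $C^1$ by the implicit
function theorem. The differential of $\omega_\Gamma$ is the partial
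differential in $z$ of $f_\Gamma(q(z,u))$ at $u=u_\Gamma(z)$. So
$\omega_\Gamma$ is $C^2$. At the minimizer $\nabla f_\Gamma$ is perpendicular
to $\bv$, and hence
\begin{equation}\label{eq:domega}
d\omega_\Gamma=\pm|\nabla f_\Gamma|\,\xi(u_\Gamma).
\end{equation}
The factor $|\nabla f_\Gamma|$ is bounded away from zero near $\partial\Gamma$.

\subsection{Proof of Lemma~\ref{lem:flight}}

Let $\Gamma_P$ be the target of $P$.

\smallskip\noindent(a) The length $\ell$ is the first zero of the uniformly
convex function $u\mapsto f_{\Gamma_P}(q(z,u))$. This zero is continuous on the
closed set $\{\omega_{\Gamma_P}\le0\}$, which contains $\overline P$. Since
$\bG$ is $C^1$ and fixes $\cS_0$, the ratio $(\cos\vf\circ\bG)/\cos\vf$ extends
continuously to $M$ and equals $1+O(\ve)$. The continuity assertions follow,
using \eqref{eq:s} for $s$.

By \eqref{eq:xi} and \eqref{eq:land}, the entries of $-\cos\vf_1\,DT_\bF$ are
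continuous on $\overline P$, positive, and uniformly bounded above and away
from zero. This persists after multiplication by $D\bG=\mathrm{Id}+O(\ve)$ and
by the ratio of cosines. That gives the first formula in \eqref{eq:DT}. The
second follows from the value of $\det DT$.

\smallskip\noindent(b) The flight of $x_*$ up to length $\ell(x_*)$ is a limit
of free flights, so it enters the interior of no scatterer. Take the function
$\omega_\Gamma$ for each scatterer $\Gamma$ that it touches at a length strictly
between $0$ and $\ell(x_*)$. If the flight is tangent to its target, take also
$-\omega_{\Gamma_P}$. A point $z\notin\cS_0$ near $x_*$ belongs to $P$ exactly
when all these functions are positive at $z$.

The assertion about partial derivatives follows from \eqref{eq:xi} and
\eqref{eq:domega}. Near $x_*$, the minimizers $u$ and $u'$ for two different
scatterers satisfy $|u-u'|\ge\ell_0/2$. By \eqref{eq:prop}, the forms $\xi(u)$
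and $\xi(u')$ have determinant $(u'-u+O(\ve))\cos\vf$. This proves
\eqref{eq:wedge}.

\smallskip\noindent(c) The function $F(z,u)=f_{\Gamma_P}(q(z,u))$ has bounded
$C^2$ norm, and $\partial_uF\le-c\eta$ at $(x,\ell(x))$. Choose $c'$ small, and
then $c_1$ much smaller. For $|z-x|\le c_1\eta^2$, the function $F(z,\cdot)$
changes sign on the interval $|u-\ell(x)|\le c'\eta$, and
$\partial_uF\le-c\eta/2$ there. By implicit differentiation, its zero
$\ell_P(z)$ is $C^2$, with first derivatives $O(\eta^{-1})$ and second
derivatives $O(\eta^{-3})$. By convexity it is the first zero. Define $T_Pz$ by
reflecting at $q(z,\ell_P(z))$ and then applying $\bG$.

\smallskip\noindent(d) Let $P'$ be the cell of $y$. By (c), the trajectory of
$y$ would reach $\Gamma_P$ at a length of at most $\ell(x)+Cc_1\eta$. Hence
$\ell(y)\le\ell(x)+Cc_1\eta$. The same holds with $x$ and $y$ exchanged. So the
two landing points are within $Cc_1$ of one another, which is less than
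$\ell_0$ if $c_1$ is small. Thus $P'=P$, and (c) gives the bound on $|Tx-Ty|$.

\smallskip\noindent(e) Put $\xi^*=-\cos\vf_1\,d(r\circ T_P)$. By
\eqref{eq:prop}, \eqref{eq:land} and $D\bG=\mathrm{Id}+O(\ve)$,
\[
\xi^*=(1+O(\ve))\,\xi(0)+(\ell+O(\ve))\,\zeta(0).
\]
Eliminating $\zeta(0)$ from \eqref{eq:prop} gives
\[
\xi(u)=\Big(1-\frac u\ell+O(\ve)\Big)\cos\vf\,dr
+\Big(\frac u\ell+O(\ve)\Big)\xi^* .
\]
Each grazing occurs at some $u\in[\ell_0,\ell-\ell_0]$, where both brackets are
positive. Now use \eqref{eq:domega}.

\smallskip
Finally, $T^{-1}=iTi$, and $iTP$ is the cell of the reversed flights. We have
$Di=\operatorname{diag}(1,-1)+O(\ve)$, while the coefficients in \eqref{eq:xi}
are uniformly bounded above and away from zero. Also $i$ changes $\cos\vf$ by a
bounded factor. Composing with $i$ therefore gives (b) and (d) for $T^{-1}$,
with opposite signs of the partial derivatives.\qed

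\end{document}
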